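\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{dfn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cX}{\mathcal X}
\newcommand{\cG}{\mathcal G}
\newcommand{\cW}{\mathcal W}
\newcommand{\cF}{\mathcal F}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\gm}{\mathfrak m}
\newcommand{\T}{\mathsf T}
\newcommand{\vep}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dv}{div}

\begin{document}

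\title{Outliers of random perturbations of arbitrary matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A_N$ be any bounded sequence of $N\times N$ matrices. We perturb it by $\delta_NE_N$, where $0<\delta_N=O(N^{-1/2})$ and $E_N$ has i.i.d.\ centered entries of unit variance. We give necessary and sufficient deterministic conditions for a region of the plane to contain no eigenvalues, or boundedly many eigenvalues, for every law of the entries. Both properties hold for all laws as soon as they hold for complex Gaussian noise. In a region with boundedly many eigenvalues we describe every limit of the eigenvalue process, through the zeros of an infinite random determinant. We assume no structure of $A_N$, no spectral gap, no higher moment and no anti-concentration. For banded Toeplitz matrices this shows that the outliers converge under a finite variance alone, as conjectured by Basak and Zeitouni and by Bordenave, Capitaine and Chapon.
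\end{abstract}
\maketitle

\section{Introduction}

Let $\{A_N\}$ be a sequence of deterministic complex $N\times N$ matrices, and set
\[
M_N:=A_N+\delta_NE_N .
\]
The following assumption is in force throughout.

\begin{assumption}\label{ass}
We have $\sup_N\|A_N\|<\infty$ and $0<\delta_N=O(N^{-1/2})$. The entries of $E_N$ are independent copies of a real or complex random variable $\xi$, whose law does not depend on $N$, with $\E\xi=0$ and $\E|\xi|^2=1$.
\end{assumption}

We write $\|\cdot\|$ for the operator norm, $\|\cdot\|_2$ for the Hilbert--Schmidt norm, and $\Xi_N$ for the counting measure of the eigenvalues of $M_N$, with multiplicity. The letter $\Omega$ denotes a connected open subset of $\C$. By \emph{Gaussian noise} we mean that $\xi$ is a standard complex Gaussian.

If $A_N$ is far from normal, $\Xi_N$ may be unrelated to the spectrum of $A_N$ even when $\delta_N$ is tiny. For banded Toeplitz matrices and $\delta_N=N^{-\gamma}$, $\gamma>1/2$, Basak and Zeitouni \cite{BZ} found two kinds of regions away from the curve traced by the symbol. In the first kind there are no eigenvalues. In the second there are boundedly many, the \emph{outliers}, and they converge to the zeros of a random analytic function. Our aim is to find the two kinds of regions, and the law of the outliers, for an arbitrary sequence $A_N$. We start with the regions of the first kind.

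\begin{theorem}\label{thm:none}
The following are equivalent.
\begin{enumerate}
\item[(a)] For Gaussian noise, $\P(\Xi_N(\mathsf C)=0)\to1$ for every compact $\mathsf C\subset\Omega$.
\item[(b)] The same holds for every law of $\xi$.
\item[(c)] For every compact $\mathsf C\subset\Omega$,
\[
\lim_{N\to\infty}\sup_{z\in\mathsf C}\delta_N\|(A_N-z)^{-1}\|=0,\qquad
\limsup_{N\to\infty}\sup_{z\in\mathsf C}\delta_N\|(A_N-z)^{-1}\|_2<1 .
\]
\end{enumerate}
\end{theorem}

Thus typical perturbations see two pseudospectra at the same level $\delta_N$, one for each norm. For $A_N=0$ and $\delta_N=N^{-1/2}$, condition (c) says that $\Omega$ lies outside the closed unit disc.

To describe the regions of the second kind, set
\begin{equation}\label{eq:nu}
\Phi_N(z):=\log\int_0^\infty e^{-t}\det\big(\delta_N^2t+(A_N-z)(A_N-z)^*\big)\,dt,\qquad
\nu_N:=\frac1{4\pi}\Delta\Phi_N .
\end{equation}
We will see that $\Phi_N(z)=\log\E|\det(M_N-z)|^2$ for every law of $\xi$. In particular $\nu_N$ is a positive measure.

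\begin{theorem}\label{thm:few}
The following are equivalent.
\begin{enumerate}
\item[(a)] For Gaussian noise, $\{\Xi_N(\mathsf C)\}_N$ is tight for every compact $\mathsf C\subset\Omega$.
\item[(b)] The same holds for every law of $\xi$.
\item[(c)] $\sup_N\nu_N(\mathsf C)<\infty$ for every compact $\mathsf C\subset\Omega$.
\end{enumerate}
\end{theorem}

\begin{remark}
If (c) fails, then for Gaussian noise the number of eigenvalues in some disc diverges in probability along a subsequence; see Proposition \ref{prop:gauss}. We do not prove this divergence for each fixed non-Gaussian law. In Theorem \ref{thm:none}, the Gaussian law in (a) cannot be replaced by an arbitrary one; see Remark \ref{rem:ex}.
\end{remark}

We turn to the law of the outliers. It depends on how the near null vectors of $A_N-z$ sit relative to the coordinates of the noise. We record this with a choice of bases. Let $\cH:=\ell^2(\N)$, and let $\Pi_r$ be the projection on the first $r$ coordinates.

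\begin{dfn}[Frames]
A \emph{frame} is a sequence of real $N\times\infty$ matrices $U_N$ whose nonzero columns are orthonormal, with the following property. For each fixed $i$ and all large $N$, the $i$-th column is a standard basis vector of $\C^N$ if $i$ is odd, and it is a unit vector whose sup norm tends to zero if $i$ is even.
\end{dfn}

Note that $U_N:\cH\to\C^N$ is a contraction, and that $U_N^\T U_N\to I$ strongly.

\begin{dfn}[Profiles]\label{dfn:profile}
Let $Y_N$ be matrices of bounded rank, and put
\[
B_N:=A_N+\delta_NY_N,\qquad K_N(z):=\delta_N(B_N-z)^{-1}.
\]
We say that $Y_N$ and two frames $U_N,V_N$ produce the \emph{profile} $(Y,\beta,K,\theta,\theta')$ in $\Omega$ if the following hold.
\begin{enumerate}
\item[(P1)] $Y$ is a finite rank operator on $\cH$ and $\|Y_N-U_NYV_N^\T\|\to0$. The eigenvalue counting measure of $B_N$ converges vaguely in $\Omega$ to a locally finite measure $\beta$. We denote its discrete support by $Z$.
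\item[(P2)] $K$ is a holomorphic function on $\Omega\setminus Z$ with values in the Hilbert--Schmidt operators on $\cH$. Locally uniformly in $\Omega\setminus Z$, the remainder $D_N(z):=K_N(z)-V_NK(z)U_N^\T$ satisfies
\[
\|D_N(z)\|\to0,\qquad \tr D_N(z)D_N(w)^*\to\theta(z,w),\qquad \tr D_N(z)D_N(w)^\T\to\theta'(z,w).
\]
\item[(P3)] $\theta(z,z)<1$ for $z\in\Omega\setminus Z$.
\end{enumerate}
\end{dfn}

A profile is deterministic and does not depend on $\xi$. The operator $K$ collects the singular values of $K_N$ that stay of order one. The kernels $\theta,\theta'$ record the joint effect of all the others.

\begin{dfn}[The limiting random field]\label{dfn:field}
Let $\tau:=\E\xi^2$, and let $g$ be the centered Gaussian variable with $\E|g|^2=1$ and $\E g^2=\tau$. Let $\cX=(\cX_{ij})_{i,j\in\N}$ have independent entries, distributed as $\xi$ when $i$ and $j$ are both odd, and as $g$ otherwise. Let $\cG=(\cG_{ij})$ be an independent array of i.i.d.\ centered Gaussian holomorphic functions with
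\begin{equation}\label{eq:G}
\E\,\cG_{ij}(z)\overline{\cG_{ij}(w)}=\frac{\theta(z,w)}{1-\theta(z,w)},\qquad
\E\,\cG_{ij}(z)\cG_{ij}(w)=\frac{\tau^2\theta'(z,w)}{1-\tau\theta'(z,w)} .
\end{equation}
With $\cW(z):=\cX+\cG(z)-Y$, set
\begin{equation}\label{eq:F}
\cF(z):=\det\big(I+\cW(z)K(z)\big):=\lim_{r\to\infty}\det\big(I+\Pi_r\cW(z)\Pi_rK(z)\Pi_r\big).
\end{equation}
\end{dfn}

For a meromorphic function $f$, let $\dv f$ be the counting measure of its zeros minus that of its poles. The following is our main result.

\begin{theorem}\label{thm:law}
\textup{(i)} Under condition \textup{(c)} of Theorem \ref{thm:few}, every subsequence has a further subsequence that admits a profile in $\Omega$.

\textup{(ii)} Suppose that there is a profile in $\Omega$, and let $\xi$ have any law. Then the limit \eqref{eq:F} exists in $L^2$, locally uniformly in $\Omega\setminus Z$. Almost surely, $\cF$ is meromorphic in $\Omega$ and is not identically zero. Moreover
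\[
\Xi_N|_\Omega\Rightarrow\beta+\dv\cF
\]
in distribution, for the vague topology.
\end{theorem}

The limit depends on $\xi$ only through $\tau$ if the odd columns, or the odd rows, of $K$ vanish. In general it depends on the whole law of $\xi$.

In many examples $A_N-z$ has a fixed number of tiny singular values and a gap above them. The determinant is then finite. Let $s_1(z)\le\dots\le s_N(z)$ be the singular values of $A_N-z$. Fix $k\ge1$ and assume that, locally uniformly in $\Omega$,
\begin{equation}\label{eq:gap}
s_k(z)=o(\delta_N),\qquad\liminf_N s_{k+1}(z)>0,\qquad\limsup_N\delta_N^2\sum_{j>k}s_j(z)^{-2}<1 .
\end{equation}
Let $S_N(z)$ and $S_N'(z)$ be the projections on the right singular vectors of $A_N-z$ and of $(A_N-z)^\T$ that belong to $s_1,\dots,s_k$. Let $A_N^\circ(z)$ be the Moore--Penrose inverse of the matrix obtained from $A_N-z$ by setting these $k$ singular values to zero.

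\begin{corollary}\label{cor:gap}
Assume \eqref{eq:gap}. Suppose that for some frames and all $z,w\in\Omega$,
\begin{equation}\label{eq:gapconv}
\begin{gathered}
\|S_N(z)-V_NS(z)V_N^\T\|\to0,\qquad\|S'_N(z)-U_NS'(z)U_N^\T\|\to0,\\
\delta_N^2\tr A_N^\circ(z)A_N^\circ(w)^*\to\theta(z,w),\qquad\delta_N^2\tr A_N^\circ(z)A_N^\circ(w)^\T\to\theta'(z,w).
\end{gathered}
\end{equation}
This can always be arranged along a subsequence.

\textup{(i)} The ranges of $S(z)$ and $S'(z)$ have local holomorphic bases $R(z),L(z):\C^k\to\cH$. For every law of $\xi$, the process $\Xi_N|_\Omega$ converges to the zeros of
\[
\det\big(L(z)^\T(\cX+\cG(z))R(z)\big).
\]

\textup{(ii)} For Gaussian noise, the limit has intensity
\[
\frac1{4\pi}\Delta\Big(\log\det R^*R+\log\det L^*L-k\log(1-\theta(z,z))\Big).
\]
If $\|A_N\|\le1$, this is at least $2k\pi^{-1}(1-|z|^2)^{-2}$.
\end{corollary}

Equality holds in the last bound for a direct sum of $k$ Jordan blocks of equal size when $\delta_N\sqrt N\to0$. So among contractions that satisfy \eqref{eq:gap}, Jordan blocks have the fewest outliers.

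\begin{remark}[Toeplitz matrices]\label{rem:toep}
Let $A_N$ be the Toeplitz matrix of a Laurent polynomial $\mathbf a$. Suppose that $\delta_N\sqrt N\to\sigma\ge0$ and $\log\delta_N=o(N)$. Let $\Omega$ be a component of the set of $z\notin\mathbf a(\mathbb S^1)$ with $\sigma^2\int|\mathbf a(\lambda)-z|^{-2}d\lambda<1$, where $d\lambda$ is the Haar probability measure on $\mathbb S^1$. Let $k$ be the modulus of the winding number of $\mathbf a$ around $\Omega$.

By the splitting theorem \cite[Section 9.2]{BG}, $s_{k+1}(z)$ stays bounded below. This is locally uniform, since singular values are Lipschitz in $z$. At one end of $\{1,\dots,N\}$ the half-line equation has a $k$-dimensional space of exponentially decaying solutions, and the transposed equation has one at the other end. Their truncations are null vectors up to exponentially small errors. Finally, $A_N$ differs from a circulant matrix in bounded rank.

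If $k=0$, Theorem \ref{thm:none} therefore applies. If $k\ge1$, then \eqref{eq:gap} and \eqref{eq:gapconv} hold along the whole sequence. The odd columns of the frames list the coordinates $1,N,2,N-1,\dots$, the columns of $R$ and $L$ are the decaying solutions, and
\[
\theta(z,w)=\int\frac{\sigma^2\,d\lambda}{(\mathbf a(\lambda)-z)\overline{(\mathbf a(\lambda)-w)}},\qquad
\theta'(z,w)=\int\frac{\sigma^2\,d\lambda}{(\mathbf a(\lambda)-z)(\mathbf a(\bar\lambda)-w)} .
\]
So the outliers converge for every $\xi$ of finite variance, including Bernoulli noise.
\end{remark}

\begin{remark}\label{rem:ex}
Other profiles occur even for very small noise. Take $\delta_N=N^{-2}$. Let $C_\ell(\vep)$ be the Jordan block of size $\ell$ with $\vep$ in its lower left corner. For $|z|<1$ its resolvent is $(\vep-z^\ell)^{-1}xy^\T+O(1)$, where $x=(1,z,\dots,z^{\ell-1})^\T$ and $y$ is $x$ reversed.

Let $N=\ell^2$ and $A_N=\bigoplus_{j\le\ell}C_\ell(\delta_N/\kappa_j)$. If $\kappa_j=1/j$, then $K$ has infinite rank. If $\kappa_j=c/\sqrt\ell$ with $0<c<1$, then $K=0$ and $\theta(z,z)=c^2(1-|z|^2)^{-2}$ near the origin.

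For $A_N=C_N(\delta_N/\kappa)$ we get $\cF(z)=1+\kappa\sum_{i,j\ge0}\xi_{ij}z^{i+j}$. With random signs and $\kappa<1/4$, this has no zeros in $|z|<1/2$, although condition (c) of Theorem \ref{thm:none} fails there.
\end{remark}

\subsection{Background, related results, and extensions}

We refer to \cite{TE} for spectral instability and pseudospectra. The global effect of small noise was studied in \cite{Sn,BPZ,VZ}, among many other works. Those results allow an error of many eigenvalues, so they do not see outliers.

Earlier limit theorems for random outliers concern specific matrices. Sj\"ostrand and Vogel \cite{SV} computed the intensity for a Jordan block with Gaussian noise. Basak and Zeitouni \cite{BZ} treated banded Toeplitz matrices under an anti-concentration assumption, and conjectured that it can be dropped. Bordenave and Capitaine \cite{BC} worked at $\delta_N=\sigma N^{-1/2}$, with bounded rank perturbations of matrices whose resolvent is bounded. They proved stability results under four moments. They also obtained zeros of Gaussian analytic functions for rank one perturbations of diagonal matrices, with all moments finite. Bordenave, Capitaine and Chapon \cite{BCC} treated banded Toeplitz matrices for all $\sigma\ge0$. Their limit theorem assumes that all moments are finite, along with further conditions on the law or on the basis, and they conjectured that a finite variance suffices. Remark \ref{rem:toep} confirms both conjectures for the convergence of the outlier process. Our statements on the absence of outliers hold in probability, whereas those of \cite{BC,BCC} are almost sure.

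Under a finite variance alone, the absence of outliers was proved for Toeplitz matrices with $\gamma>1/2$ in \cite{BZ}, and for $A_N=0$ by Bordenave, Chafa\"i and Garc\'ia-Zelada \cite{BCG}. Han \cite{Han} treated deformations of bounded rank; see \cite{Tao} for the earlier result under four moments.

Several of our tools come from these works. The expansion of the determinant in orthogonal minors is used in \cite{BZ}. Its combination with truncation and normal families is due to \cite{BCG}. Comparison with a matrix that differs in bounded rank, and covariances of the form \eqref{eq:G}, appear in \cite{BC,BCC}. The Gaussian integrals in Section \ref{sec:gauss} are standard in the study of moments of characteristic polynomials. Han and Song \cite{HS} compare a log-determinant with the logarithm of its second moment, up to $o(N)$, for matrices with a variance profile. The bound in Corollary \ref{cor:gap}(ii) is the curvature inequality for Cowen--Douglas operators \cite{CD,Mi}, and Lemma \ref{lem:curv} is in the same spirit.

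\subsection{Outline of the proof}

We regard $\det(M_N-z)$ as a polynomial in the entries of $E_N$. The first new ingredient is that the density of $\nu_N$ bounds the mean degree of this polynomial, weighted by the $L^2$ norms of its homogeneous parts. If $\nu_N$ is locally bounded, then so is the mean degree, on average. A perturbation $\delta_NY_N$ of bounded rank then makes the deterministic determinant comparable to the random one at a single point. Subharmonicity spreads this to all of $\Omega$ and yields a profile. Conversely, for Gaussian noise the logarithm of the determinant deviates from $\Phi_N$ by at most the logarithm of the mean degree. This gives the necessity of the conditions.

Given a profile, we expand $\det(M_N-z)/\det(B_N-z)$ in homogeneous parts. Outside a bounded block, the noise can be replaced by Gaussians, and Wick's formula identifies the limit.

It remains to show that the limit does not vanish identically. This is where earlier works need anti-concentration. The second new ingredient is that the range of $K(z)$ consists of eigenvectors, with eigenvalue $z$, of a single bounded operator. Eigenvectors for distinct eigenvalues are linearly independent. So vanishing at all $z$ imposes infinitely many independent linear conditions on one row of the noise.

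\subsection*{Outline of the rest of the paper}
Section \ref{sec:moment} contains the second moment estimates, and Section \ref{sec:gauss} treats Gaussian noise. Profiles are constructed in Section \ref{sec:profile}. Section \ref{sec:conv} proves the convergence of the determinant, and Section \ref{sec:anti} shows that the limit is nonzero. The theorems are proved in Section \ref{sec:proofs} and the corollary in Section \ref{sec:cor}. We often write $\delta$ for $\delta_N$. Constants $C$ do not depend on $N$.

\section{The second moment of the determinant}\label{sec:moment}

For an $N\times N$ matrix $M$, let $\gm_k(M)$ be the sum of the squared moduli of its $k\times k$ minors. Let $X$ have independent centered entries of unit variance. Distinct minors of $X$ are orthogonal in $L^2$, and a $k\times k$ minor has second moment $k!$. Hence
\begin{equation}\label{eq:Z}
\cZ_s(M):=\int_0^\infty e^{-t}\det(st+MM^*)\,dt=\sum_{k=0}^Nk!\,s^k\gm_{N-k}(M)=\E|\det(M+\sqrt sX)|^2 .
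\end{equation}
In particular $\Phi_N(z)=\log\cZ_{\delta^2}(A_N-z)$.

Let $(\mathsf k,\mathsf t)$ be a random pair with law proportional to $e^{-t}(\delta^2t)^k\gm_{N-k}(M)\,dt$, and write $\langle\cdot\rangle$ for its expectation. We call $\bar k:=\langle\mathsf k\rangle$ the \emph{mean degree}. For $M=A_N-z$ we denote it by $\bar k_N(z)$. Given $\mathsf k$, the variable $\mathsf t$ has the Gamma law with parameter $\mathsf k+1$. Given $\mathsf t=t$, the mean of $\mathsf k$ is
\[
d(t):=\delta^2t\,\tr(\delta^2t+MM^*)^{-1}.
\]
Therefore
\begin{equation}\label{eq:means}
\langle\mathsf t\rangle=\bar k+1,\qquad\langle d(\mathsf t)\rangle=\bar k,\qquad\langle\mathsf t\,d(\mathsf t)\rangle=\langle\mathsf k(\mathsf k+1)\rangle\le(N+1)\bar k .
\end{equation}

\begin{lemma}\label{lem:curv}
For all $z\in\C$,
\[
\partial\bar\partial\Phi_N(z)\ge\frac{\bar k_N(z)}{\|A_N-z\|^2+(N+1)\delta^2}.
\]
In particular, $\bar k_N(z)\,dz\le C\nu_N(dz)$ on every bounded set.
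\end{lemma}

\begin{proof}
Let $M=A_N-z$ and $\psi_t(z)=\log\det(\delta^2t+MM^*)$. Differentiation gives
\[
\partial\bar\partial\psi_t=\delta^2t\,\tr\big[(\delta^2t+MM^*)^{-1}(\delta^2t+M^*M)^{-1}\big]\ge\frac{d(t)}{\|M\|^2+\delta^2t}.
\]
Since $\Phi_N=\log\int e^{\psi_t-t}dt$, we have
\[
\partial\bar\partial\Phi_N=\langle\partial\bar\partial\psi_{\mathsf t}\rangle+\langle|\partial\psi_{\mathsf t}|^2\rangle-|\langle\partial\psi_{\mathsf t}\rangle|^2\ge\langle\partial\bar\partial\psi_{\mathsf t}\rangle .
\]
By the Cauchy--Schwarz inequality, this is at least $\langle d(\mathsf t)\rangle^2/\langle d(\mathsf t)(\|M\|^2+\delta^2\mathsf t)\rangle$. Now use \eqref{eq:means}.
\end{proof}

The next lemma describes the effect of perturbations of bounded rank.

\begin{lemma}\label{lem:rank}
\textup{(i)} If $\rank Y\le m$, then $\cZ_{\delta^2}(M+\delta Y)\le e(1+\|Y\|)^{2m}\cZ_{\delta^2}(M)$.

\textup{(ii)} There is a matrix $Y$ with $\|Y\|\le1$ and $\rank Y\le2e\bar k$ such that
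\[
\cZ_{\delta^2}(M)\le2e^{4e\bar k(\bar k+1)}|\det(M+\delta Y)|^2 .
\]
\end{lemma}

\begin{proof}
By scaling we may take $\delta=1$.

(i) For $t\ge1$ we have $[M+Y,\sqrt tI]=[M,\sqrt tI]\,S$, where $S$ is the identity plus the block $Y/\sqrt t$ in the lower left corner. At most $m$ singular values of $S$ exceed one, and each is at most $1+\|Y\|$. Taking $N$-th exterior powers gives
\[
\det\big(t+(M+Y)(M+Y)^*\big)\le(1+\|Y\|)^{2m}\det(t+MM^*).
\]
To conclude, note that $\int_0^\infty e^{-t}h\,dt\le e\int_1^\infty e^{-t}h\,dt$ for every increasing $h\ge0$.

(ii) The last inequality also shows that $\mathsf t\ge1$ with probability at least $1/e$. As $d$ is increasing, $d(1)\le e\bar k$. Let $s_i$ be the singular values of $M$. Choose $Y$, diagonal in the singular bases, so that $M+Y$ has singular values $\max(s_i,1)$. Then $\|Y\|\le1$ and $\rank Y\le2d(1)$. By Markov's inequality, $\mathsf t\le t_0:=2\bar k+2$ with probability at least $1/2$. Hence
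\[
\cZ_1(M)\le2\prod_i(t_0+s_i^2)\le2\prod_i\max(s_i,1)^2\Big(1+\frac{2t_0}{1+s_i^2}\Big)\le2e^{2t_0d(1)}|\det(M+Y)|^2 .\qedhere
\]
\end{proof}

We next rewrite these bounds in terms of resolvents. For a Hilbert--Schmidt operator $K$, put
\[
Q(K):=\int_0^\infty e^{-t}\det(I+tK^*K)\,dt .
\]
For an invertible matrix $M$ we have $Q(\delta M^{-1})=\cZ_{\delta^2}(M)/|\det M|^2$. Also $Q(K)\ge\|K\|_2^2$. If $K=K'+K''$ with $\rank K'\le r$, then interlacing of singular values gives
\begin{equation}\label{eq:split}
\det(I+tK^*K)\le(1+t\|K\|^2)^r\exp(t\|K''\|_2^2).
\end{equation}
So for every $\lambda>0$, the function $Q(\lambda K)$ is bounded on sets that are compact in the Hilbert--Schmidt norm.

Let $X$ again have independent centered entries of unit variance. Define $P_k$ by
\begin{equation}\label{eq:Pk}
\det\big(I+t(X-Y)K\big)=\sum_kt^kP_k(X,Y,K).
\end{equation}

\begin{lemma}\label{lem:cont}
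Fix $m$, and consider matrices $Y$ with $\rank Y\le m$ and $\|Y\|\le m$. The constants below do not depend on the dimension or on the laws of the entries.
\begin{enumerate}
\item[(i)] For every $\lambda>0$, $\sum_k\lambda^{2k}\E|P_k|^2\le C_mQ(\lambda K)$.
\item[(ii)] If $\|K\|_2,\|K'\|_2\le m$, then
\[
\|P_k(X,Y,K)-P_k(X,Y',K')\|_{L^2}\le C_{k,m}\big(\|Y-Y'\|+\|K-K'\|_2\big).
\]
\item[(iii)] For an infinite array $X$, the map $K\mapsto\det(I+(X-Y)K)\in L^2$ extends continuously from finitely supported matrices to all Hilbert--Schmidt operators on $\cH$. On compact sets, its modulus of continuity depends only on $m$ and on the set.
\end{enumerate}
\end{lemma}

\begin{proof}
For invertible $K$, \eqref{eq:Z} and Lemma \ref{lem:rank}(i) give
\[
\E|\det(I+(X-Y)K)|^2=|\det K|^2\cZ_1(K^{-1}-Y)\le C_mQ(K).
\]
By continuity the inequality holds for all $K$. Apply it to $tK$ and average over $|t|=\lambda$ to get (i).

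Take $\lambda=1/(2\|K\|_2)$ in (i) and use \eqref{eq:split} with $r=0$. This gives $\|P_k\|_{L^2}\le C_m(2\|K\|_2)^k$. Now $P_k$ is a polynomial in $(Y,K)$, and the rank is at most $2m$ on the complex line through $Y$ and $Y'$. Cauchy's estimate on that line gives (ii).

For (iii), each $P_k$ extends by (ii). By (i) with $\lambda=2$, the series $\sum_kP_k$ converges in $L^2$, uniformly on compact sets.
\end{proof}

By scaling, the lemma also applies when the entries have any common variance in a bounded range.

\section{Gaussian noise}\label{sec:gauss}

This section proves a Weyl law whose remainder depends only on the local number of eigenvalues.

\begin{proposition}\label{prop:gauss}
Let the noise be Gaussian and let $f(z)=(1-|z-z_0|^2/\rho^2)_+^3$. Then
\[
\E|\Xi_N(f)-\nu_N(f)|\le C\log(2+\nu_N(f)),
\]
where $C$ depends only on $z_0$, $\rho$ and the bounds in Assumption \ref{ass}.
\end{proposition}

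We derive this from a pointwise estimate.

\begin{lemma}\label{lem:gauss}
Let $G$ have i.i.d.\ standard complex Gaussian entries. For every matrix $M$ and every $\delta>0$,
\[
\E\big|\log|\det(M+\delta G)|^2-\log\cZ_{\delta^2}(M)\big|\le6\log(6+\bar k)+20 .
\]
\end{lemma}

\begin{proof}
Take $\delta=1$. Put $\vep=1/(6+\bar k)$ and $s=1-2\vep$. Write $M+G=M'+\sqrt{2\vep}\,G''$, where $M'=M+\sqrt s\,G'$ and $G',G''$ are independent copies of $G$. Let $\ell(\eta):=\E\log\det(\eta+M'M'^*)$. By \eqref{eq:Z}, $\det(\eta+M'M'^*)\le\cZ_\eta(M')$ and $\E\cZ_{2\vep}(M')=\cZ_1(M)$. So Jensen's inequality gives
\begin{equation}\label{eq:up}
\ell(2\vep)\le\log\cZ_1(M).
\end{equation}

For a lower bound, we write the inverse determinant as a Gaussian integral and average over $G'$:
\[
\E\det(\vep+M'M'^*)^{-1}=\pi^{-N}\int_{\C^N}(1+s|\phi|^2)^{-N}\exp\Big(-\vep|\phi|^2-\frac{|M^*\phi|^2}{1+s|\phi|^2}\Big)d\phi .
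\]
The substitution $u=\phi(1+s|\phi|^2)^{-1/2}$ maps $\C^N$ onto the ball $s|u|^2<1$, with Jacobian $(1+s|\phi|^2)^{-N-1}$. We have $(1+s|\phi|^2)e^{-\vep|\phi|^2}\le1/\vep$. On the ball, $1\le e^{t-st|u|^2}$ for every $t>0$. Therefore
\[
e^{-\ell(\vep)}\le\E\det(\vep+M'M'^*)^{-1}\le\frac{e^t}{\vep\det(st+MM^*)} .
\]
Use this with $(1-\vep)t$ in place of $t$ and integrate against $e^{-t}dt$. We get $\cZ_{s'}(M)\le\vep^{-2}e^{\ell(\vep)}$, where $s'=s(1-\vep)\ge1-3\vep\ge1/2$. By Jensen's inequality, $\cZ_{s'}(M)/\cZ_1(M)=\langle(s')^{\mathsf k}\rangle\ge(s')^{\bar k}\ge e^{-6}$. Hence
\begin{equation}\label{eq:low}
\ell(\vep)\ge\log\cZ_1(M)-2\log(6+\bar k)-6 .
\end{equation}

Now condition on $M'$. By unitary invariance we may take it diagonal, with entries $s_i\ge0$. The logarithm of the modulus of the determinant is subharmonic in each entry. So deleting the off-diagonal entries of $G''$ can only decrease its expectation. Jensen's formula, and the fact that $\E\log|G_{11}|^2>-\log2$, give
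\[
\E\log|s_i+\sqrt{2\vep}\,G_{11}|^2\ge\log\max(s_i^2,\vep)\ge3\log(s_i^2+\vep)-2\log(s_i^2+2\vep).
\]
Summing over $i$ and using \eqref{eq:up} and \eqref{eq:low}, we obtain
\[
\E\log|\det(M+G)|^2\ge3\ell(\vep)-2\ell(2\vep)\ge\log\cZ_1(M)-6\log(6+\bar k)-18 .
\]
Finally, the positive part of $\log(|\det(M+G)|^2/\cZ_1(M))$ has expectation at most one.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:gauss}]
We have
\[
\Xi_N(f)-\nu_N(f)=\frac1{4\pi}\int\Delta f\,\big(\log|\det(M_N-z)|^2-\Phi_N(z)\big)\,dz .
\]
Apply Lemma \ref{lem:gauss} and the bound $\log(6+\bar k_N)\le\log(6+f\bar k_N)+\log(1/f)$. The function $|\Delta f|\log(1/f)$ is integrable on the disc. By Jensen's inequality, the expected error is therefore at most $C\log(2+\int f\bar k_N\,dz)$. Lemma \ref{lem:curv} gives $\int f\bar k_N\,dz\le C\nu_N(f)$.
\end{proof}

\section{Construction of profiles}\label{sec:profile}

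In this section we prove Theorem \ref{thm:law}(i). The frames come from the following lemma.

\begin{lemma}\label{lem:frame}
Let $a^N_\alpha\in\C^N$, $\alpha\in\N$, be countably many bounded sequences of vectors. Along a subsequence there are a frame $U_N$ and vectors $a_\alpha\in\cH$ such that $a^N_\alpha-U_Na_\alpha\to0$ for each $\alpha$.
\end{lemma}

\begin{proof}
We may assume that the vectors are real and have norm at most one. Add to the family the normalized indicators of disjoint sets of size $\lfloor\sqrt N\rfloor$. Reorder the coordinates so that $\sum_\alpha2^{-\alpha}a^N_\alpha(i)^2$ is nonincreasing in $i$. Then $a^N_\alpha(i)^2\le2^\alpha/i$.

Pass to a subsequence along which each $a^N_\alpha(i)$ converges. Let $r_N\to\infty$ slowly. Then the restriction of each $a_\alpha^N$ to the first $r_N$ coordinates converges in $\ell^2$, and the remainder tends to zero in sup norm. Use the first $r_N$ coordinate vectors as the odd columns of $U_N$.

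Along a further subsequence, all inner products of the remainders converge. Go through the remainders in order, and discard each one whose distance to the span of those already kept tends to zero. Infinitely many are kept, because of the added indicators. The Gram--Schmidt procedure turns them into orthonormal vectors. Each is a finite combination of remainders with convergent coefficients, so it tends to zero in sup norm and is orthogonal to the odd columns. Use a slowly growing number of them as the even columns.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:law}(i)]
\emph{Step 1: choice of $Y_N$.} For $\Omega'\Subset\Omega$, let $p_N^{\Omega'}(z):=\int_{\Omega'}\log|z-w|^2\nu_N(dw)$. These functions are locally bounded above and bounded in $L^1_{\rm loc}$. Fix discs $O_0\Subset O_1\Subset\Omega$. By Lemma \ref{lem:curv}, $\int_{O_0}(\bar k_N+|p_N^{O_1}|)\,dz\le C$. So there are points $z_N\in O_0$ at which $\bar k_N$ and $p_N^{O_1}$ are bounded.

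Apply Lemma \ref{lem:rank}(ii) to $A_N-z_N$. This gives matrices $Y_N$ of bounded rank and norm. Put $B_N=A_N+\delta Y_N$ and
\[
u_N(z):=\log|\det(B_N-z)|^2-\Phi_N(z).
\]
Then $u_N(z_N)\ge-C$. Also $u_N\le C$ everywhere, by Lemma \ref{lem:rank}(i) and the bound $|\det M|^2\le\cZ_{\delta^2}(M)$.

\emph{Step 2: bounds throughout $\Omega$.} Let $\Omega'$ be a connected open set with $O_1\subset\Omega'\Subset\Omega$. The function $u_N+p_N^{\Omega'}$ is subharmonic and bounded above in $\Omega'$, and it is bounded below at $z_N$. A sequence of subharmonic functions that is bounded above on a connected open set either tends to $-\infty$ locally uniformly or has a subsequence converging in $L^1_{\rm loc}$ \cite[Theorem 4.1.9]{Ho}. It follows that $u_N$ is bounded in $L^1_{\rm loc}(\Omega)$.

The eigenvalue counting measure of $B_N$ is $\nu_N+\Delta u_N/(4\pi)$, so it is locally bounded. Along a subsequence it converges to a measure $\beta$ with discrete support $Z$. On a relatively compact open subset of $\Omega\setminus Z$, the matrix $B_N$ has no eigenvalues for large $N$. There $-u_N$ is subharmonic and bounded in $L^1$, hence locally bounded above. By Lemma \ref{lem:rank}(i),
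\begin{equation}\label{eq:Qbd}
\|K_N(z)\|_2^2\le Q(K_N(z))=\frac{\cZ_{\delta^2}(B_N-z)}{|\det(B_N-z)|^2}\le Ce^{-u_N(z)}\le C,
\end{equation}
locally uniformly in $\Omega\setminus Z$.

\emph{Step 3: the frames.} Fix a countable dense subset of $\Omega\setminus Z$. At each of its points, and for each $p$, consider the $p$-th largest singular value of $K_N(z)$ and its two singular vectors. Include also the nonzero singular values of $Y_N$ and their singular vectors. Pass to a subsequence along which these singular values converge, and apply Lemma \ref{lem:frame} on each side to obtain $U_N$ and $V_N$. This gives (P1).

By \eqref{eq:Qbd}, the part of $K_N(z)$ beyond its $p$ largest singular values has norm at most $Cp^{-1/2}$. So at each chosen point $V_N^\T K_N(z)U_N$ converges in norm to an operator $K(z)$, and $\|K_N(z)-V_NK(z)U_N^\T\|\to0$. By Cauchy's estimates the $K_N$ are locally equicontinuous, so both statements hold locally uniformly in $\Omega\setminus Z$. The limit $K$ is holomorphic and locally bounded in the Hilbert--Schmidt norm. It is therefore holomorphic for that norm. Montel's theorem gives the convergence of the two kernels along a further subsequence. This proves (P2).

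\emph{Step 4: the bound on $\theta$.} Fix $z$ and $\vep>0$, and choose $r$ with $\|K(z)-\Pi_rK(z)\Pi_r\|_2\le\vep$. Multiply $K_N(z)$ on both sides by the projections orthogonal to the first $r$ columns of the frames. This does not increase any singular value. The result is within $\vep+o(1)$ of $D_N(z)$ in Hilbert--Schmidt norm, so its operator norm is at most $\vep+o(1)$. Using $\log(1+x)\ge x/(1+x)$, we find
\[
\liminf_N\log\det(I+tK_N^*K_N)\ge\frac{t\,(\theta(z,z)^{1/2}-\vep)_+^2}{1+t\vep^2}.
\]
Let $\vep\to0$. Fatou's lemma and \eqref{eq:Qbd} give $\int_0^\infty e^{-t(1-\theta(z,z))}dt<\infty$, which is (P3).
\end{proof}

\section{Convergence to the limiting random field}\label{sec:conv}

Fix a profile in $\Omega$. The entries of $\cX+\cG(z)$ are independent and centered, with variance $1/(1-\theta(z,z))$. So Lemma \ref{lem:cont}(iii) shows that \eqref{eq:F} converges in $L^2$, locally uniformly in $\Omega\setminus Z$. The approximants are holomorphic, and the mean value inequality shows that $\cF$ is a random holomorphic function there. Set
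\[
H_N(z,t):=\det\big(I+t(E_N-Y_N)K_N(z)\big),\qquad\text{so that}\qquad H_N(z,1)=\frac{\det(M_N-z)}{\det(B_N-z)} .
\]

\begin{proposition}\label{prop:conv}
There is a random holomorphic function $\Gamma$ on $\Omega$ such that $H_N(\cdot,1)$ converges in law to $e^\Gamma\cF$, for the topology of locally uniform convergence in $\Omega\setminus Z$.
\end{proposition}

We need two lemmas. The first is a form of the invariance principle of \cite{MOO}.

\begin{lemma}\label{lem:inv}
Let $P^N$ be a vector, of fixed length, of polynomials in the entries of $E_N$. Suppose that they have bounded degree, are affine in each entry, and are bounded in $L^2$. Let $\widetilde E_N$ be obtained from $E_N$ by replacing the entries in a set $\Lambda_N$ with independent copies of $g$. If $\max_{(i,j)\in\Lambda_N}\E|\partial_{ij}P^N|^2\to0$, then
\[
\E\varphi(P^N(E_N))-\E\varphi(P^N(\widetilde E_N))\to0
\]
for every smooth compactly supported $\varphi$.
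\end{lemma}

\begin{proof}
By orthogonality of the monomials, the numbers $I_{ij}:=\E|\partial_{ij}P^N|^2$ are the same for all independent centered entries of unit variance, and $\sum I_{ij}\le C$.

Suppose first that $\xi$ is bounded, and replace the entries one at a time. The variables $\xi$ and $g$ have the same real moments up to order two. By Taylor's formula, one replacement costs at most $C\E|\partial_{ij}P^N|^3$. Hypercontractivity for multilinear polynomials of bounded degree, in independent centered variables with bounded fourth moments, bounds this by $CI_{ij}^{3/2}$. The total cost tends to zero.

In general, approximate $\xi$ in $L^2$ by a bounded centered variable of unit variance. The associated Gaussian can be coupled so that it approximates $g$. By orthogonality again, an error $\vep$ in the entries changes $P^N$ by $O(\vep)$ in $L^2$, uniformly in $N$.
\end{proof}

\begin{lemma}\label{lem:wick}
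Fix $r$. Let $D(z)$ be matrices of size $N-r$ that satisfy the three limits in \textup{(P2)}. Let $X_{12},X_{21},X_{22}$ be independent matrices of sizes $r\times(N-r)$, $(N-r)\times r$ and $(N-r)\times(N-r)$, whose entries are independent copies of $g$. Then the variables
\[
\tr(X_{22}D(z))^j,\qquad\big(X_{12}D(z)(X_{22}D(z))^{j-1}X_{21}\big)_{pq},\qquad j\ge1,\quad p,q\le r,
\]
converge in finite dimensional distributions to Gaussian processes $\gamma_j(z)$ and $\cG_{j,pq}(z)$. All these processes are independent. The $\cG_{j,pq}$ are centered, with
\[
\E\,\cG_{j,pq}(z)\overline{\cG_{j,pq}(w)}=\theta(z,w)^j,\qquad\E\,\cG_{j,pq}(z)\cG_{j,pq}(w)=\tau^{j+1}\theta'(z,w)^j .
\]
The process $\gamma_j$ has covariance $j\theta(z,w)^j$ and pseudo-covariance $j(\tau\theta'(z,w))^j$. Its mean is $(\tau\theta'(z,z))^{j/2}$ for even $j$ and zero for odd $j$.
\end{lemma}

\begin{proof}
Expand a joint moment of these variables and their conjugates by Wick's formula. Two factors $X$ can be paired only if they come from the same block. Pairing them identifies their row indices and their column indices, with weight $1$, $\tau$ or $\bar\tau$.

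Each factor $D$ carries one column index of $X$ and one row index. A pairing therefore glues the factors $D$ into closed loops, alternately through row and column indices. A loop has even length $2c$, and it contributes the trace of a product of $2c$ matrices of the form $D$, $\bar D$, $D^\T$ or $D^*$. This trace is at most $\max\|D\|_2^2\max\|D\|^{2c-2}$ in modulus. So only pairings in which every loop has length two survive in the limit. Each such loop contributes $\theta$, $\theta'$ or a conjugate of one of them.

In a surviving pairing, if two factors $X$ are paired, then so are their successors and so are their predecessors in the two words. Hence words are matched letter by letter. An open word is matched with an open word that has the same $j,p,q$. A trace of length $j$ is matched with another trace of length $j$, in $j$ possible ways, or with itself by a half turn when $j$ is even. The sum over these matchings is Wick's formula for the stated Gaussian family. Since Gaussian laws are determined by their moments, the lemma follows.
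\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:conv}]
\emph{Step 1: the limit.} Take the Gaussian processes of Lemma \ref{lem:wick} for all $p,q\in\N$, independent of $\cX$. Their covariances are holomorphic in $z$ and antiholomorphic in $w$, so they have holomorphic versions. For $|t|^2\theta(z,z)<1$, put
\[
\cG(z,t):=\sum_{j\ge1}(-t)^j\cG_j(z),\qquad\Gamma(z,t):=-\sum_{j\ge1}\frac{(-t)^j}j\gamma_j(z),
\]
\[
H(z,t):=e^{\Gamma(z,t)}\det\big(I+t(\cX+\cG(z,t)-Y)K(z)\big).
\]
The series converge in $L^2$, because $|\theta'(z,z)|\le\theta(z,z)$. By Lemma \ref{lem:cont}(iii), $H$ is almost surely holomorphic in $t$ on this disc. The array $\cG(z,1)$ has the covariances \eqref{eq:G}. So we may take $\cG=\cG(\cdot,1)$, and then $H(z,1)=e^{\Gamma(z)}\cF(z)$ with $\Gamma:=\Gamma(\cdot,1)$.

The function $\theta(z,z)=\lim\|D_N(z)\|_2^2$ is subharmonic and bounded in $\Omega\setminus Z$. It therefore satisfies the maximum principle across the points of $Z$, and it stays away from one near them. So $\E|\Gamma(z)|^2$ is bounded near each point of $Z$. Thus $\Gamma$ is almost surely square integrable there, and it extends holomorphically to $\Omega$.

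\emph{Step 2: reduction to Taylor coefficients.} Fix a compact subset of $\Omega\setminus Z$. By (P2) and (P3), on this set $K_N(z)$ is the sum of a matrix of bounded rank and norm and a matrix whose Hilbert--Schmidt norm is at most some $c<1$. By \eqref{eq:split} and Lemma \ref{lem:cont}(i), there is $\lambda>1$ such that, for large $N$ and uniformly on the set,
\begin{equation}\label{eq:tail}
\sum_k\lambda^{2k}\,\E|P_k(E_N,Y_N,K_N(z))|^2\le C .
\end{equation}
So $H_N(\cdot,1)$ is locally bounded in $L^2$, and hence tight as a sequence of holomorphic functions. Also, the tail of its series is uniformly small in $L^2$. It is thus enough to show that finitely many of the coefficients $P_k(E_N,Y_N,K_N(z))$, at finitely many points $z$, converge jointly in law to the Taylor coefficients of $H(z,\cdot)$.

\emph{Step 3: truncation.} Fix $r$. Write $K^r=\Pi_rK\Pi_r$ and $Y^r=\Pi_rY\Pi_r$, and set
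\[
D_N^r:=(I-V_N\Pi_rV_N^\T)D_N(I-U_N\Pi_rU_N^\T),\quad K_N^r:=V_NK^rU_N^\T+D_N^r,\quad Y_N^r:=U_NY^rV_N^\T .
\]
We have $\|D_N-D_N^r\|_2\le2\sqrt r\,\|D_N\|\to0$. Therefore
\[
\lim_{r\to\infty}\limsup_{N\to\infty}\big(\|K_N-K_N^r\|_2+\|Y_N-Y_N^r\|\big)=0 .
\]
By Lemma \ref{lem:cont}(ii), the coefficients for $(Y_N^r,K_N^r)$ approximate those for $(Y_N,K_N)$ in $L^2$. By Lemma \ref{lem:cont}(iii), the Taylor coefficients of $H$ with $K^r$ in place of $K$ converge in probability to those of $H$. So it suffices to prove the convergence for each fixed $r$.

\emph{Step 4: replacement by Gaussians.} Let $I_N$ and $J_N$ be the sets of coordinates given by the odd columns among the first $r$ columns of $U_N$ and of $V_N$. The even columns tend to zero in sup norm, and $\|D_N\|\to0$. Hence
\[
\max_{i\notin I_N}\|K_N^re_i\|\to0,\qquad\max_{j\notin J_N}\|e_j^\T K_N^r\|\to0 .
\]
If the $i$-th column of $K_N^r$ is set to zero, the coefficient $P_k$ no longer involves the $i$-th row of $E_N$. So Lemma \ref{lem:cont}(ii) gives $\E|\partial_{ij}P_k|^2\le C\|K_N^re_i\|^2$. In the same way, $\E|\partial_{ij}P_k|^2\le C\|e_j^\T K_N^r\|^2$. By Lemma \ref{lem:inv}, we may replace all entries outside $I_N\times J_N$ with independent copies of $g$.

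\emph{Step 5: the Gaussian model.} Complete the first $r$ columns of $U_N$ and of $V_N$ to real orthonormal bases. An array of independent copies of $g$ is invariant in law under real orthogonal changes of basis. So in the new bases the noise has independent blocks $X_{11},X_{12},X_{21},X_{22}$. The block $X_{11}$ is distributed as the $r\times r$ corner of $\cX$, and the other three are as in Lemma \ref{lem:wick}. The matrices $K_N^r$ and $Y_N^r$ become $K^r\oplus D$ and $Y^r\oplus0$, where $D$ satisfies the limits in (P2). By Schur's formula, for small $t$ the determinant in \eqref{eq:Pk} equals
\[
\det(I+tX_{22}D)\,\det\Big(I_r+t\big[X_{11}-Y^r-tX_{12}D(I+tX_{22}D)^{-1}X_{21}\big]K^r\Big).
\]
Each Taylor coefficient of this expression is a fixed polynomial in $X_{11}$ and in the variables of Lemma \ref{lem:wick}. That lemma gives the required limit.
\end{proof}

\section{Anti-concentration of the limiting random field}\label{sec:anti}

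\begin{proposition}\label{prop:nonzero}
For every profile and every law of $\xi$, $\P(\cF\equiv0)=0$.
\end{proposition}

The proof rests on two observations. First, let $T$ be a weak limit point of the operators $V_N^\T A_NV_N$. We have $(A_N-z)K_N(z)=\delta(I-Y_NK_N(z))$, which tends to zero in norm. Multiply by $V_N^\T$ on the left and by $U_N$ on the right, and use (P2). This gives
\begin{equation}\label{eq:eig}
(T-z)K(z)=0,\qquad z\in\Omega\setminus Z .
\end{equation}

Second, we can expand the determinant along a row. Put
\[
\cF_n(z):=\det\big(I+\cW(z)K(z)(I-\Pi_n)\big).
\]
Then $\cF_0=\cF$, and $\cF_n$ depends only on the rows of $\cW$ with index larger than $n$.

\begin{lemma}\label{lem:row}
For each $n\ge1$ there is a random holomorphic function $v_n:\Omega\setminus Z\to\cH$, depending only on the rows of $\cW$ with index larger than $n$, such that $Tv_n(z)=zv_n(z)$ and, almost surely for each $z$,
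\begin{equation}\label{eq:row}
\cF_{n-1}(z)=\cF_n(z)+\sum_j\cW_{nj}(z)\,v_{n,j}(z).
\end{equation}
If $Y=0$, then $\E v_n(z)=K(z)e_n$.
\end{lemma}

\begin{proof}
Replace $K$ by $K\Pi_m$, with $m>n$. Then $\cF_{n-1}$ becomes the finite determinant
\[
\det\Big(1_{p=q}+\sum_j\cW_{pj}K_{jq}\Big)_{n\le p,q\le m}.
\]
Expanding along the row $p=n$ gives \eqref{eq:row} with $v_n^{(m)}=\sum_qc_qKe_q$. Here the $c_q$ are the cofactors, which depend only on the rows $n+1,\dots,m$. By \eqref{eq:eig}, $v^{(m)}_n(z)\in\ker(T-z)$. If $Y=0$, then $\E c_q=1_{q=n}$.

The entries of the $n$-th row are independent of each other and of the later rows, and their variances are at least one. So $\E\|v_n^{(m)}-v_n^{(m')}\|^2$ is at most the second moment of the difference of the two corresponding determinants. By Lemma \ref{lem:cont}(iii), this tends to zero locally uniformly in $z$ as $m,m'\to\infty$. We let $v_n$ be the limit.
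\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:nonzero}]
Fix distinct points $z_l$ that converge in $\Omega\setminus Z$. Suppose that $\cF_n\not\equiv0$ and $\cF_{n-1}\equiv0$. As $\Omega\setminus Z$ is connected, $\cF_n(z_l)\ne0$ for all large $l$. By \eqref{eq:row}, $v_n(z_l)\ne0$ for all large $l$, outside a null event.

Condition on $\cG$ and on the rows of $\cX$ with index larger than $n$, and suppose that infinitely many of the vectors $v_n(z_l)$ are nonzero. Choose $m$ of them. They are eigenvectors of $T$ with distinct eigenvalues, so they are linearly independent. Hence there is a set $J$ of $m$ coordinates on which their restrictions are linearly independent. Condition also on $\cX_{nj}$ for $j\notin J$. By \eqref{eq:row}, the $m$ equations $\cF_{n-1}(z_l)=0$ now determine the values of the $m$ independent variables $\cX_{nj}$, $j\in J$. They hold with probability at most $\rho^m$, where $\rho:=\sup_x\P(\xi=x)<1$.

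Since $m$ is arbitrary, $\P(\cF_n\not\equiv0,\ \cF_{n-1}\equiv0)=0$. Thus $\P(\cF\equiv0)\le\P(\cF_n\equiv0)$ for every $n$. Finally $\|K(z_1)(I-\Pi_n)\|_2\to0$, so $\cF_n(z_1)\to1$ in $L^2$ by Lemma \ref{lem:cont}(iii).
\end{proof}

\section{Proofs of Theorems \ref{thm:law}, \ref{thm:few} and \ref{thm:none}}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:law}(ii)]
By Proposition \ref{prop:conv} and Skorokhod's representation, we may assume that $H_N(\cdot,1)\to e^\Gamma\cF$ almost surely, locally uniformly in $\Omega\setminus Z$. Take a closed disc in $\Omega$ that contains no point of $Z$ except possibly its center $\zeta$. Let $q_N$ be the monic polynomial whose roots are the eigenvalues of $B_N$ in the disc. Then $q_N\to(z-\zeta)^{\beta(\{\zeta\})}$.

The function $q_NH_N(\cdot,1)$ is holomorphic in the disc, and its zeros there are the eigenvalues of $M_N$. It converges uniformly on the boundary, hence on the whole disc. The limit is $(z-\zeta)^{\beta(\{\zeta\})}e^{\Gamma}\cF$. So $\cF$ is meromorphic in $\Omega$. By Proposition \ref{prop:nonzero} it is not identically zero, and $e^\Gamma$ has no zeros. Hurwitz's theorem gives $\Xi_N|_\Omega\to\beta+\dv\cF$.
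\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:few}]
Under (c), Theorem \ref{thm:law} shows that every subsequence has a further subsequence along which $\Xi_N|_\Omega$ converges to a locally finite point process. This gives (b), and (b) contains (a). If (c) fails, then $\nu_N(f)\to\infty$ along a subsequence, for some $f$ as in Proposition \ref{prop:gauss} with support in $\Omega$. For Gaussian noise $\Xi_N(f)/\nu_N(f)\to1$ in probability along it, so (a) fails.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:none}]
Assume (c) and take $Y_N=0$. By Montel's theorem, every subsequence has a further subsequence with a profile in which $K=0$ and $\beta=0$. Then $\cF\equiv1$, and Theorem \ref{thm:law}(ii) gives (b). Again (b) contains (a).

Assume (a). By Theorems \ref{thm:few} and \ref{thm:law}, every subsequence has a further subsequence with a profile, and for Gaussian noise $\beta+\dv\cF=0$ almost surely. We claim that $K\equiv0$.

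Suppose not, and let $n$ be the first index with $K(\cdot)e_n\not\equiv0$. Then $\cF=\cF_{n-1}$. The operator $Y$ is Hilbert--Schmidt, so by the Cameron--Martin theorem the laws of $\cX-Y$ and $\cX$ are equivalent. Hence $\cF$ has almost surely no zeros in $\Omega\setminus Z$ also when $Y$ is replaced by $0$, and we make this replacement. By Lemma \ref{lem:row}, $v_n\not\equiv0$ with positive probability.

On that event choose two points $z_1\ne z_2$, from a fixed countable dense set, at which $v_n$ is nonzero. Choose two coordinates $j,j'$ on which $v_n(z_1)$ and $v_n(z_2)$ are linearly independent. Condition on everything except $(\cX_{nj},\cX_{nj'})$. By \eqref{eq:row}, some value of this pair makes $\cF(z_1)=0$ and $\cF(z_2)=1$. By Hurwitz's theorem, all nearby values also produce a zero of $\cF$. This has positive probability, which is a contradiction.

So $K\equiv0$. Then $\cF\equiv1$, $\beta=0$ and $Z=\emptyset$. Thus $\|K_N(z)\|\to0$ and $\|K_N(z)\|_2^2\to\theta(z,z)<1$, locally uniformly in $\Omega$. The same limits hold for $\delta(A_N-z)^{-1}=K_N(z)(I-Y_NK_N(z))^{-1}$. Since the initial subsequence was arbitrary, (c) follows.
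\end{proof}

\section{Proof of Corollary \ref{cor:gap}}\label{sec:cor}

We first construct a profile near each point, and then one in all of $\Omega$.

\emph{Step 1: local profiles.} Fix $a\in\Omega$. Let $p,q$ be the $N\times k$ matrices of left and right singular vectors of $A_N-a$ that belong to $s_1,\dots,s_k$. Put $Y_N^a:=pq^*$. By \eqref{eq:gap}, the inverse $J_N(z):=(A_N+Y_N^a-z)^{-1}$ is bounded on a fixed disc around $a$. On that disc define
\[
R_N:=J_Np,\qquad L_N^\T:=q^*J_N,\qquad\cE_N:=I_k-q^*J_Np .
\]
Woodbury's formula gives $(A_N-z)^{-1}=J_N+R_N\cE_N^{-1}L_N^\T$. Comparing the $k$-th largest singular values of the two sides, we get $1/s_k\le C+C/\|\cE_N\|$. Hence $\cE_N=o(\delta)$. This extends by continuity to the eigenvalues of $A_N$.

We also have
\[
(A_N-z)R_N=p\,\cE_N,\qquad L_N^\T(A_N-z)=\cE_Nq^*,\qquad q^*R_N=L_N^\T p=I_k-\cE_N .
\]
By the gap, $R_N$ and $L_N$ are thus within $o(1)$ of well conditioned bases of the ranges of $S_N(z)$ and $S_N'(z)$. The difference $J_N-A_N^\circ$ has bounded norm and rank at most $2k$, so $\delta\|J_N-A_N^\circ\|_2\to0$. The functions $R_N$, $L_N$ and $\delta J_N$ are holomorphic and bounded in Hilbert--Schmidt norm. Lemma \ref{lem:frame} and Montel's theorem, applied to a countable cover of $\Omega$ by such discs, now show that \eqref{eq:gapconv} can be arranged along a subsequence.

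Assume \eqref{eq:gapconv}. Along a further subsequence, locally uniformly in each disc of the cover, $R_N=V_NR+o(1)$ and $L_N=U_NL+o(1)$, where $R$ and $L$ are holomorphic bases of the ranges of $S$ and $S'$. Also $Y_N^a=U_NY^aV_N^\T+o(1)$, with $L^\T Y^aR=I_k$. A second use of Woodbury's formula gives
\[
K_N^a:=\delta(A_N+\delta Y_N^a-z)^{-1}=\delta J_N+\delta(1-\delta)R_N\big(\delta+(1-\delta)\cE_N\big)^{-1}L_N^\T .
\]
The last term equals $V_NRL^\T U_N^\T+o(1)$. So $Y_N^a$ produces a profile in the disc, with $\beta=0$, $K=RL^\T$, and the kernels of \eqref{eq:gapconv}.

\emph{Step 2: a profile in $\Omega$.} Fix the center $b$ of one of the discs, and take $Y_N:=Y_N^b$ and $Y:=Y^b$. In the disc around $a$,
\[
\frac{\det(A_N+\delta Y_N-z)}{\det(A_N+\delta Y_N^a-z)}=\det\big(I+(Y_N-Y_N^a)K_N^a\big)\longrightarrow\det(L^\T YR).
\]
The zeros of the limit do not depend on the choice of the bases, and $b$ is not among them. As $\Omega$ is connected, they form a discrete set. By Hurwitz's theorem, (P1) holds with $\beta=\dv\det(L^\T YR)$.

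Away from this set, $K_N=K_N^a(I+(Y_N-Y_N^a)K_N^a)^{-1}$ differs from $K_N^a$ in bounded rank. This gives (P2) and (P3), with the same kernels and with $K=R(L^\T YR)^{-1}L^\T$. Therefore
\[
\cF=\frac{\det\big(L^\T(\cX+\cG)R\big)}{\det(L^\T YR)} .
\]
So $\beta+\dv\cF$ is the zero set of the numerator. Its law does not depend on the further subsequence, and part (i) follows from Theorem \ref{thm:law}(ii).

\emph{Step 3: the intensity.} For Gaussian noise, the entries of $\cX+\cG(z)$ are i.i.d.\ circular Gaussians of variance $1/(1-\theta(z,z))$. By unitary invariance,
\[
\E\log\big|\det\big(L^\T(\cX+\cG)R\big)\big|^2=\log\det R^*R+\log\det L^*L-k\log(1-\theta(z,z))+c_k,
\]
where $c_k$ is a constant. Applying $\Delta/(4\pi)$ gives the intensity. The term involving $\theta$ is subharmonic.

Suppose now that $\|A_N\|\le1$. Then \eqref{eq:eig} gives $TR(z)=zR(z)$ with $\|T\|\le1$, so $\Omega$ lies in the open unit disc. Put $\widetilde R:=(I-T^*T)^{1/2}R$. This function is holomorphic, and $\widetilde R^*\widetilde R=(1-|z|^2)R^*R$. Hence $\log\det R^*R+k\log(1-|z|^2)$ is subharmonic. In other words,
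\[
\frac1{4\pi}\Delta\log\det R^*R\ge\frac k{\pi(1-|z|^2)^2}.
\]
The same argument, applied to $A_N^\T$, gives this bound for $L$. Adding the two bounds proves part (ii). \qed

\end{document}
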